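\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\title[Essential codimension and group actions]{Essential codimension and the rigidity of amenable group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Sep}{\mathcal{S}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\M}{\mathbb{M}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove an equivariant essential codimension theorem and a matching existence theorem. We apply them to strongly outer, equivariantly $\Z$-stable actions of countable amenable groups on unital stably finite simple nuclear C*-algebras: a unital equivariant embedding which is invertible in $KK^G$ and on traces is approximately unitarily equivalent to a cocycle conjugacy. It follows that a countable torsion-free amenable group has only one strongly outer action on each strongly self-absorbing C*-algebra, up to cocycle conjugacy, as conjectured by Szab\'o.
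\end{abstract}

\maketitle

\section{Introduction}

To two projections $P, Q \in \mathbb{B}(l_2)$ with compact difference, Brown, Douglas and Fillmore (BDF) attached an integer $[P:Q]$, their \emph{essential codimension} \cite{BDF}. It is the Fredholm index of $QP : Pl_2 \to Ql_2$, and it is the only obstruction to moving one projection onto the other by a local unitary.

\begin{thm}[BDF]\label{thm:BDF}
Two projections in $\mathbb{B}(l_2)$ with compact difference are conjugate by a unitary in $1 + \K$ precisely when their essential codimension vanishes.
\end{thm}

Lee \cite{Lee} recognized $[P:Q]$ as a $KK$-class, which ties Theorem \ref{thm:BDF} to the stable uniqueness theorems of Lin \cite{Lin} and Dadarlat--Eilers \cite{DE}. Loreaux and Ng \cite{LN} extended Theorem \ref{thm:BDF} to pairs of absorbing representations, under restrictions which make the Paschke dual algebra $K_1$-injective. Szab\'o \cite{SzaboUniq} has since removed these restrictions. Building on \cite{GSstable}, he also allowed for group actions.

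Such theorems are wanted for classification. They have served that purpose for simple nuclear C*-algebras \cite{CGSTW} and for group actions on Kirchberg algebras \cite{GSKP}. Much less is known about actions on stably finite algebras. To our knowledge it has been open even whether a torsion-free amenable group can act on the Jiang--Su algebra $\Z$, or on the CAR algebra, in two essentially different strongly outer ways. For the hyperfinite II$_1$ factor $\R$, uniqueness is Ocneanu's theorem \cite{Ocneanu}. The goal of this paper is to bring essential codimension to bear on this problem.

Let $\alpha$ and $\beta$ be actions of a group $G$ on unital C*-algebras $\A$ and $\B$. They are \emph{cocycle conjugate} if there are an isomorphism $\Phi : \A \to \B$ and unitaries $c_g \in \B$ with $c_{gh} = c_g\beta_g(c_h)$ and $\Ad c_g \circ \beta_g \circ \Phi = \Phi \circ \alpha_g$. The action $\alpha$ is \emph{equivariantly $\Z$-stable} if it is cocycle conjugate to $\alpha \otimes \id_\Z$. It is \emph{strongly outer} if, for every $g \neq 1$, the automorphism $\alpha_g$ is outer, and so is its extension to $\pi_\tau(\A)''$ for every $\alpha_g$-invariant $\tau$ in the tracial state space $T(\A)$.

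\begin{thm}\label{thm:Main}
Let $G$ be a countable amenable group. Let $\alpha$ and $\beta$ be strongly outer, equivariantly $\Z$-stable actions of $G$ on unital separable simple nuclear C*-algebras $\A$ and $\B$ which have tracial states. Suppose that $\phi : \A \to \B$ is a unital equivariant *-homomorphism which is invertible in $KK^G$ and induces a bijection $T(\B) \to T(\A)$.

Then there are unitaries $w_n \in \B$ such that $\Ad w_n \circ \phi$ converges pointwise to an isomorphism $\Phi$, and $w_n\beta_g(w_n^*)$ converges to a cocycle $c_g$ with $\Ad c_g \circ \beta_g \circ \Phi = \Phi \circ \alpha_g$. In particular, $\alpha$ and $\beta$ are cocycle conjugate.
\end{thm}

We do not assume the UCT. The group may have torsion, and the trace simplex and the action on it are arbitrary. For $\Z$-stable algebras as above, equivariant $\Z$-stability is automatic when there are finitely many extremal traces \cite{SzaboSI}. By the recent preprint \cite{OpenAI}, which we do not use, it is automatic in general.

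For the trivial group, Theorem \ref{thm:Main} is Schafhauser's $KK$-rigidity theorem \cite{SchRigid}. Like that result, it starts from an embedding; we do not construct one from an abstract $KK^G$-equivalence. This is enough for the following.

\begin{thm}\label{thm:SSA}
Let $G$ be a countable torsion-free amenable group and $\D$ a strongly self-absorbing C*-algebra. Then any two strongly outer actions of $G$ on $\D$ are cocycle conjugate.
\end{thm}

This was conjectured by Szab\'o \cite{SzaboTF}, who proved it for groups built from the trivial group by extensions by $\mathbb{Z}$ and increasing unions. Earlier cases are due to Kishimoto \cite{Kishimoto}, Sato \cite{Sato}, Matui \cite{Matui} and Matui--Sato \cite{MSactions}, among others. The purely infinite case is due to Gabe and Szab\'o \cite{GSKP}. What is new here is the stably finite case.

In Section \ref{sec:TraceKernel} we study the trace-kernel extension, following the strategy of \cite{SchAF, CGSTW, SchRigid}. The main result there is an equivariant absorption theorem (Theorem \ref{thm:Absorption}) in the spirit of Elliott--Kucerovsky \cite{EK}. Its proof combines the excision method of Kirchberg and of Matui--Sato \cite{MS} with a F\o lner averaging like that of \cite{GSKP}.

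In Section \ref{sec:EssCodim} we prove the analogue of Theorem \ref{thm:BDF} for equivariant lifts (Theorem \ref{thm:Uniqueness}), together with an existence theorem (Theorem \ref{thm:Lifting}). Our absorption theorem treats all lifts at once. As a result a stable uniqueness statement suffices, and $K_1$-injectivity is not needed.

In Section \ref{sec:Rigidity} we deduce Theorems \ref{thm:Main} and \ref{thm:SSA}.

Section \ref{sec:Technical} contains a technical lemma of Rokhlin type which is used in Section \ref{sec:TraceKernel}. Related statements appear in \cite{Ocneanu} for factors and in \cite{GHV} for special trace simplices, and the passage from one trace to all traces is in the spirit of \cite{SW}.

\section{The trace-kernel extension}
\label{sec:TraceKernel}

Throughout, $G$ is a countable amenable group, and a \emph{$G$-algebra} is a C*-algebra with an action of $G$. The actions on $\A$, $\B$, $\C$ are denoted by $\alpha$, $\beta$, $\gamma$. All *-homomorphisms between unital algebras are unital. We write $x \approx_\epsilon y$ for $\|x - y\| < \epsilon$.

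\begin{df}
A $G$-algebra is \emph{admissible} if it is unital, separable, simple, nuclear and infinite dimensional. It is \emph{regular} if, in addition, it has a tracial state and the action is strongly outer and equivariantly $\Z$-stable.
\end{df}

From now on $\C$ is a regular $G$-algebra. Let $\C_\infty =_{df} l^\infty(\C)/c_0(\C)$. Let $T_\infty$ be the set of \emph{limit traces} $(x_n) \mapsto \lim_{n \to \omega}\tau_n(x_n)$ on $\C_\infty$, where $\tau_n \in T(\C)$ and $\omega$ is a free ultrafilter. For $x = (x_n)$ we have
\[
\sup_{\tau \in T_\infty}|\tau(x)| = \limsup_n \sup_{\tau \in T(\C)}|\tau(x_n)|.
\]
Put $\|x\|_2 =_{df} \sup_{\tau \in T_\infty}\tau(x^*x)^{1/2}$ and $\J =_{df} \{x : \|x\|_2 = 0\}$. The \emph{trace-kernel extension} is the extension of $G$-algebras
\[
0 \longrightarrow \J \longrightarrow \C_\infty \overset{q}{\longrightarrow} \C^\infty \longrightarrow 0.
\]
We denote all the induced actions by $\gamma$, and we also regard limit traces as traces on $\C^\infty$.

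We often use the diagonal argument known as Kirchberg's \emph{$\epsilon$-test} \cite{Kirchberg}. Let $X_n$ be sets and $f^k_n : X_n \to [0,\infty)$ functions. Suppose that for all $m$ and $\epsilon > 0$ some $(x_n) \in \prod X_n$ has $\limsup_n f^k_n(x_n) < \epsilon$ for $k \leq m$. Then some $(x_n)$ has $\lim_n f^k_n(x_n) = 0$ for all $k$. So consider countably many equations in bounded unknowns, expressed by $\|\cdot\|$ on $\C_\infty$, by $\|\cdot\|_2$, or uniformly in limit traces. They have an exact solution as soon as any finitely many have approximate solutions. In particular, the unit ball of $\C^\infty$ is $\|\cdot\|_2$-complete.

Let $\Sep \subseteq \C^\infty$ be a unital C*-subalgebra and let $\mu$ be a probability measure on a compact metrizable space $\Omega$. A *-homomorphism $\iota$ from $C(\Omega)$ or $L^\infty(\Omega,\mu)$ into $\C^\infty$ is \emph{independent of $\Sep$} if its range commutes with $\Sep$ and
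\[
\tau(\iota(f)s) = \tau(s)\int f\,d\mu \qquad (s \in \Sep,\ \tau \in T_\infty).
\]
Such a map is isometric for the $2$-norms. By completeness it extends from $C(\Omega)$ to $L^\infty(\Omega,\mu)$, and the extension inherits all commutation and equivariance relations.

\begin{lem}\label{lem:Lebesgue}
For every separable unital $\Sep \subseteq \C^\infty$ there is a *-homomorphism $L^\infty[0,1] \to \C^\infty$ which is independent of $\Sep$ and whose range consists of invariant elements.
\end{lem}

\begin{proof}
Since $\gamma$ is equivariantly $\Z$-stable and $\Z \cong \Z^{\otimes\infty}$, there is a sequence of embeddings $\Z \to \C$ which is asymptotically central and asymptotically invariant. A fast enough subsequence embeds $\Z$ into the invariant part of $\C^\infty \cap \Sep'$. For $s \in \Sep_+$ and $\tau \in T_\infty$, the functional $z \mapsto \tau(zs)$ is a multiple of the unique trace of $\Z$. Finally, $\Z$ contains a positive contraction with Lebesgue distribution \cite[Theorem 2.1]{Rordam}.
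\end{proof}

\begin{lem}\label{lem:LiftUnitary}
Let $\Sep \subseteq \C_\infty$ be a separable invariant C*-subalgebra. Every invariant unitary $w \in \C^\infty \cap q(\Sep)'$ lifts to an invariant unitary in $\C_\infty \cap \Sep'$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:Lebesgue}, choose an invariant element $t$ with Lebesgue distribution which is independent of $C^*(q(\Sep), w)$. Put $z = e^{2\pi i t}$. Then $\tau((wz)^n) = 0$ for all $n \neq 0$ and $\tau \in T_\infty$. So the functional calculus of $wz$ extends to $L^\infty(\mathbb{T})$, and $wz = e^{ih}$ for an invariant self-adjoint $h \in \C^\infty \cap q(\Sep)'$. Since $w = e^{ih}e^{-2\pi i t}$, it suffices to lift elements such as $h$.

Let $x$ be a self-adjoint lift of $h$, and let $\E$ be the invariant C*-algebra generated by $\Sep$ and $x$. By \cite[Lemma 1.4]{Kasparov}, $\E \cap \J$ has an approximate unit $\{e_n\}$ which is quasicentral in $\E$ and asymptotically invariant. The elements $(1 - e_n)x(1 - e_n)$ lift $h$, asymptotically commute with $\Sep$, and are asymptotically invariant. Now apply the $\epsilon$-test.
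\end{proof}

The next proof uses Lemma \ref{lem:Technical}, which we postpone to Section \ref{sec:Technical}.

\begin{lem}\label{lem:Rokhlin}
Let $\Sep \subseteq \C^\infty$ be separable, unital and invariant, let $K \subseteq G \setminus \{1\}$ be finite, and let $\epsilon > 0$.
\begin{enumerate}
\item[(a)] There are a projection $p \in \C^\infty \cap \Sep'$ and $\delta > 0$ such that $p\gamma_g(p) = 0$ for $g \in K$, and $\tau(ps) = \delta\tau(s)$ for $s \in \Sep$ and $\tau \in T_\infty$.
\item[(b)] There are a finite set $L \subseteq G$ and projections $\{e_h\}_{h \in L}$ in $\C^\infty \cap \Sep'$ with sum $1$ such that, for all contractions $\{x_h\}_{h \in G}$ in $\Sep$ and all $g \in K$,
\[
\Big\|\gamma_g\Big(\sum_{h \in L} e_h x_h\Big) - \sum_{h \in L} e_h \gamma_g(x_{g^{-1}h})\Big\|_2 < \epsilon.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Lemma \ref{lem:Technical} gives an equivariant copy of a Bernoulli shift which is independent of $\Sep$. It is generated by independent, identically distributed real random variables $\{t_h\}_{h \in G}$ without atoms, with $\gamma_g(t_h) = t_{gh}$. For $L \subseteq G$ finite and $h \in L$, let $e^L_h$ be the indicator of the event that $t_h = \max_{k \in L}t_k$. These projections have measure $1/|L|$ and sum to $1$, and $\gamma_g(e^L_h) = e^{gL}_{gh}$.

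For (a), take $L = \{1\} \cup K \cup K^{-1}$ and $p = e^L_1$. For $g \in K$ we have $t_1 > t_g$ on $p$, and $t_g > t_1$ on $\gamma_g(p)$.

For (b), take $e_h = e^L_h$. The first term in the display equals $\sum_{h \in gL} e^{gL}_h\gamma_g(x_{g^{-1}h})$. The partitions for $L$ and $gL$ agree on the event that the maximum over $L \cup gL$ is attained in $L \cap gL$. So the $2$-norm in question is at most $2(|L \triangle gL|/|L|)^{1/2}$, and a F\o lner set will do.
\end{proof}

We will use the following classification of maps into $\C^\infty$, which involves no actions.

\begin{thm}[{\cite[Theorem A]{CETW}}]\label{thm:CETW}
Let $\A$ be unital, separable and nuclear, and let $\Lambda : T(\C^\infty) \to T(\A)$ be continuous and affine. Then there is a *-homomorphism $\theta : \A \to \C^\infty$ with $\tau \circ \theta = \Lambda(\tau)$ for all $\tau$, and it is unique up to unitary equivalence.
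\end{thm}

\begin{lem}\label{lem:Tracial}
Let $\A$ be an admissible $G$-algebra.
\begin{enumerate}
\item[(a)] Two equivariant *-homomorphisms $\theta, \theta' : \A \to \C^\infty$ which induce the same map on traces are conjugate by an invariant unitary.
\item[(b)] A *-homomorphism $\theta : \A \to \C^\infty$ which induces an equivariant map on traces is unitarily equivalent to an equivariant *-homomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
(a): By Theorem \ref{thm:CETW}, $\theta' = \Ad w \circ \theta$ for some unitary $w$. Each $\gamma_h(w)$ also conjugates $\theta$ to $\theta'$. Take $\{e_h\}$ as in Lemma \ref{lem:Rokhlin}(b), commuting with $\theta(\A)$ and the $\gamma_h(w)$. The unitary $v = \sum_h e_h\gamma_h(w)$ conjugates $\theta$ to $\theta'$, and $\|\gamma_g(v) - v\|_2 < \epsilon$ for $g \in K$. Apply the $\epsilon$-test.

(b): By Theorem \ref{thm:CETW}, $\theta_h =_{df} \gamma_h \circ \theta \circ \alpha_h^{-1}$ equals $\Ad w_h \circ \theta$ for some unitary $w_h$. Take $\{e_h\}$ commuting with $\theta(\A)$ and the $w_h$, and put $v = \sum_h e_hw_h$. Then $\Ad v \circ \theta = \sum_h e_h\theta_h$. Since $\gamma_g \circ \theta_{g^{-1}h} = \theta_h \circ \alpha_g$, we get
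\[
\|\gamma_g(v\theta(a)v^*) - v\theta(\alpha_g(a))v^*\|_2 < \epsilon \qquad (g \in K,\ \|a\| \leq 1).
\]
Apply the $\epsilon$-test to $v$.
\end{proof}

We now turn to absorption. Let $\A$ be admissible and let $\theta : \A \to \C^\infty$ be an equivariant *-homomorphism. A \emph{carrier} for $\theta$ is a separable unital invariant C*-subalgebra $\E \subseteq \C_\infty$ with $q(\E) = \theta(\A)$. Given a carrier, we write
\[
\I =_{df} \E \cap \J \qquad\text{and}\qquad \pi =_{df} \theta^{-1} \circ q : \E \to \A.
\]
We keep this notation for the rest of the section.

\begin{lem}\label{lem:Excision}
Let $\lambda$ be a pure state of $\A$, let $F \subseteq \E$ and $K \subseteq G \setminus \{1\}$ be finite, let $\epsilon > 0$, and let $c \in \J$ be a positive contraction. Then there is $s \in \J$ with $s^*s = c$ such that
\[
s^*xs \approx_\epsilon \lambda(\pi(x))c \quad\text{and}\quad s^*x\gamma_g(s) \approx_\epsilon 0 \qquad (x \in F,\ g \in K).
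\]
\end{lem}

\begin{proof}
Pure states can be excised \cite[Theorem 1.4.10]{BO}. So there is $a \in \A_+$ of norm one with $a(b - \lambda(b))a \approx_\epsilon 0$ for $b \in \pi(F)$. Take $p$ and $\delta$ from Lemma \ref{lem:Rokhlin}(a) for $\Sep = \theta(\A)$, and lift $p\theta(a)$ to a positive contraction $f \in \C_\infty$. Consider the finitely many elements
\[
f(x - \lambda(\pi(x)))f \quad\text{and}\quad fx\gamma_g(f) \qquad (x \in F,\ g \in K).
\]
Each such element $r$ has $\|q(r)\| < \epsilon$. So there is a positive contraction $e \in \J$ with $\|(1 - e)r\| < \epsilon$ for all of them. Put $f' = (1 - e)f(1 - e)$.

We claim that there is $s$ with $s^*s = c$ and $f's = s$. Let $0 < \eta < 1$. For $\tau \in T_\infty$,
\[
\tau((f' - 1 + \eta)_+) = \delta\,\tau(\theta((a - 1 + \eta)_+)).
\]
This is bounded away from $0$ uniformly in $\tau$, because $\A$ is unital and simple. Represent $c$ and $f'$ by positive contractions $c_n$ and $f_n$ in $\C$. Since $c \in \J$, for large $n$ and all $\tau \in T(\C)$ we have
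\[
d_\tau((c_n - \eta)_+) \leq \tau(c_n)/\eta < d_\tau((f_n - 1 + \eta)_+),
\]
where $d_\tau(y) = \lim_k\tau(y^{1/k})$. The algebra $\C$ has strict comparison \cite[Corollary 4.6]{Rordam}. Hence $(c_n - 2\eta)_+ = s_n^*s_n$ with $s_ns_n^* \in her((f_n - 1 + \eta)_+)$. Then $\|s_n^*s_n - c_n\| \leq 2\eta$ and $\|f_ns_n - s_n\| \leq \eta$. The claim follows from the $\epsilon$-test.

Since $s^*s = s^*f's \leq s^*(1 - e)s$, we have $es = 0$. Then $s^*fs = s^*s$, so $fs = s$. Therefore $s^*(x - \lambda(\pi(x)))s$ and $s^*x\gamma_g(s)$ have the form $s^*(1 - e)rs'$ with $r$ as above and $\|s'\| \leq 1$. So they have norm less than $\epsilon$.
\end{proof}

An \emph{$(\A,\I)$-module} is a countably generated $G$-Hilbert $\I$-module with a unital equivariant left action of $\A$. Let $H$ be such a module, and put $X = \I \oplus H$. For $x \in \E$, let $\hat{x} \in \mathbb{B}(X)$ act as $x$ on $\I$ and as $\pi(x)$ on $H$. Define the $G$-algebra
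\[
\E_H =_{df} \{(a, S) \in \A \oplus \mathbb{B}(X) : S - \hat{x} \in \mathbb{K}(X) \text{ for } x \in \pi^{-1}(a)\}.
\]
It contains the compact operators $\mathbb{K}(X)$ as an ideal, and it contains $\E$ via $x \mapsto (\pi(x), \hat{x})$. Thus $\E_H = \E + \mathbb{K}(X)$ is the sum of the extension $\E$ with the trivial extension given by $H$.

\begin{thm}\label{thm:Absorption}
The inclusion $\E \to \C_\infty$ extends to an equivariant *-homomorphism $\kappa : \E_H \to \C_\infty$ which maps $\mathbb{K}(X)$ injectively into $\J$.
\end{thm}

\begin{proof}
\emph{Step 1.} Let $\eta_1, \dots, \eta_n \in H$, and let $F \subseteq \E$ and $K \subseteq G \setminus \{1\}$ be finite. We find $w_1, \dots, w_n \in \J$ for which, to any prescribed accuracy,
\begin{equation}\label{eq:Step1}
w_i^*xw_j \approx \langle \eta_i, \pi(x)\eta_j\rangle \quad\text{and}\quad w_i^*x\gamma_g(w_j) \approx 0 \qquad (x \in F,\ g \in K).
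\end{equation}

The completely positive map $a \mapsto [\langle \eta_i, a\eta_j\rangle] \in \M_n(\I)$ is nuclear. So on $\pi(F)$ it is close to $\chi \circ \omega$, where $\omega : \A \to \M_m$ is unital completely positive (u.c.p.) and $\chi : \M_m \to \M_n(\I)$ is completely positive. Take a square root of the Choi matrix of $\chi$, and replace $\omega$ by a finite multiple of itself. This gives $c_{k,i} \in \I$ with
\[
\langle \eta_i, a\eta_j\rangle \approx \sum_{k,l}\omega(a)_{kl}\,c_{k,i}^*c_{l,j} \qquad (a \in \pi(F)).
\]
Fix a pure state $\lambda$ of $\A$. Its GNS representation is faithful and contains no nonzero compact operator. By Glimm's lemma \cite[Proposition 1.7.1]{BO}, there are $d_k \in \E$ with $\omega(\pi(x))_{kl} \approx \lambda(\pi(d_k^*xd_l))$ for $x \in F$.

Choose a positive contraction $c \in \I$ with $cc_{k,i} \approx c_{k,i}$. Apply Lemma \ref{lem:Excision} to $c$ and to the elements $d_k^*xd_l$ and $d_k^*x\gamma_g(d_l)$, with $\epsilon$ small enough. The elements $w_i = \sum_k d_ksc_{k,i}$ satisfy \eqref{eq:Step1}.

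\emph{Step 2.} We construct a linear map $V : H \to \J$ such that
\begin{equation}\label{eq:V}
V(\xi)^*xV(\xi') = \langle \xi, \pi(x)\xi'\rangle \quad\text{and}\quad \gamma_g(V(\xi)) = V(g\xi)
\end{equation}
for all $\xi, \xi' \in H$, $x \in \E$ and $g \in G$.

It suffices to define $V$ on a countable dense invariant subset of $H$, since the first identity with $x = 1$ lets us extend linearly and isometrically. By the $\epsilon$-test, we need only satisfy finitely many instances of \eqref{eq:V} approximately.

Let $L \subseteq G$ be a F\o lner set for the group elements involved. By Step 1, we can choose elements $w(\eta) \in \J$, for finitely many $\eta \in H$, such that
\[
\gamma_h(w(h^{-1}\xi))^*\,x\,\gamma_{h'}(w(h'^{-1}\xi')) \approx \delta_{h,h'}\langle \xi, \pi(x)\xi'\rangle
\]
to any prescribed accuracy, for $h, h', \xi, \xi', x$ in any prescribed finite sets. Put
\[
V(\xi) = |L|^{-1/2}\sum_{h \in L}\gamma_h(w(h^{-1}\xi)).
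\]
Then the first identity in \eqref{eq:V} holds approximately. Also, $\gamma_g(V(\xi))$ is given by the formula for $V(g\xi)$ with $gL$ in place of $L$. The summands are almost orthogonal, so
\[
\|\gamma_g(V(\xi)) - V(g\xi)\|^2 \approx \frac{|L \triangle gL|}{|L|}\,\|\xi\|^2,
\]
which is small.

\emph{Step 3.} Expanding $y^*y$ by means of \eqref{eq:V} shows that $y = 0$ for $y = xV(\xi) - V(\pi(x)\xi)$, and also for $y = V(\xi b) - V(\xi)b$ with $b \in \I$. In particular, $\I V(H) = 0$. So the map $W : X \to \J$ given by $W(b \oplus \xi) = b + V(\xi)$ is equivariant and $\I$-linear, and it satisfies
\[
W(\zeta)^*W(\zeta') = \langle \zeta, \zeta'\rangle \quad\text{and}\quad W(\hat{x}\zeta) = xW(\zeta).
\]
Hence $\zeta\langle \zeta', \cdot\,\rangle \mapsto W(\zeta)W(\zeta')^*$ defines an injective equivariant *-homomorphism $\kappa : \mathbb{K}(X) \to \J$. It satisfies $\kappa(\hat{x}k) = x\kappa(k)$ for $x \in \E$, and $\kappa(\hat{b}) = b$ for $b \in \I$. These two identities show that $x + k \mapsto x + \kappa(k)$ is a well-defined *-homomorphism on $\E_H$.
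\end{proof}

\section{Essential codimension}
\label{sec:EssCodim}

We use the Fredholm picture of equivariant Kasparov theory \cite{Kasparov}. Let $\A$ and $\I$ be separable $G$-algebras, with $\A$ unital. An adjointable operator $T$ between $(\A,\I)$-modules is an \emph{intertwiner} if $aT = Ta$ and $g(T) = T$ for all $a \in \A$ and $g \in G$. It is an \emph{essential intertwiner} if these relations hold modulo compact operators.

An \emph{even cycle} $(X^0, X^1, T)$ is an essential intertwiner $T : X^0 \to X^1$ which is unitary modulo compacts. An \emph{odd cycle} $(X, P)$ is a self-adjoint essential intertwiner of $X$ which is idempotent modulo compacts. A cycle is \emph{degenerate} if all the relations hold exactly. Compressing by the unit of $\A$ shows that these cycles describe $KK^G(\A,\I)$ and $KK^G_1(\A,\I)$.

We need Kasparov's theorem that homotopy and operator homotopy define the same groups. For the equivariant case, see \cite[Remarque 5.11]{BS} and also \cite{GSstable, SzaboUniq}. It says:
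\begin{itemize}
\item[$(*)$] A cycle has class zero if and only if, after a degenerate cycle is added to it, it can be joined to a degenerate cycle by a norm-continuous path of cycles on the same modules.
\end{itemize}

The next lemma is an approximate form of the stable uniqueness theorem of \cite{Lin, DE, GSstable}. We include its short proof.

\begin{lem}\label{lem:Stable}
Let $(X^0, X^1, T)$ be an even cycle of class zero. Then there are an $(\A,\I)$-module $Y$ and unitaries $T_n : X^0 \oplus Y \to X^1 \oplus Y$ such that $T_n - (T \oplus 1)$ is compact and
\[
\|aT_n - T_na\| \to 0, \qquad \|g(T_n) - T_n\| \to 0 \qquad (a \in \A,\ g \in G).
\]
\end{lem}

\begin{proof}
By $(*)$, for some $Y$ the operator $T \oplus 1_Y$ is joined through cycles to a unitary intertwiner $U$. Consider the equivariant Paschke dual algebra of $X^0 \oplus Y$, that is, its essential intertwiners modulo compacts. There $U^*(T \oplus 1)$ is a unitary homotopic to $1$. So modulo compacts it equals $e^{ix_1}\cdots e^{ix_m}$, for some self-adjoint essential intertwiners $x_j$.

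Take an approximate unit $\{e_n\}$ of $\mathbb{K}(X^0 \oplus Y)$ which asymptotically commutes with $\A$ and is asymptotically invariant \cite[Lemma 1.4]{Kasparov}. The operators $x_{j,n} = (1 - e_n)x_j(1 - e_n)$ have the same two asymptotic properties. Put $T_n = Ue^{ix_{1,n}}\cdots e^{ix_{m,n}}$.
\end{proof}

\begin{df}\label{df:EssCodim}
Let $\A$ be admissible, and let $\theta : \A \to \C^\infty$ be an equivariant *-homomorphism with carrier $\E$. A \emph{lift of $\theta$ in $\E$} is a pair $(\psi, u)$, where $\psi : \A \to \E$ is a *-homomorphism with $q \circ \psi = \theta$, and $u$ is a cocycle of unitaries $u_g \in 1 + \I$ with $\Ad u_g \circ \gamma_g \circ \psi = \psi \circ \alpha_g$.

A lift makes $\I$ into an $(\A,\I)$-module $\I_{\psi,u}$, with $\A$ acting through $\psi$ and with $g \cdot b = u_g\gamma_g(b)$. The \emph{essential codimension} of two lifts is
\[
[(\psi,u) : (\psi',u')] =_{df} [\I_{\psi,u}, \I_{\psi',u'}, 1] \in KK^G(\A,\I).
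\]
\end{df}

For the trivial group this is the class of the pair $(\psi,\psi')$, as in \cite{Lee, LN}. Here is the analogue of Theorem \ref{thm:BDF}.

\begin{thm}\label{thm:Uniqueness}
Let $(\psi,u)$ and $(\psi',u')$ be lifts of $\theta$. Their essential codimension vanishes in some carrier if and only if there is a unitary $w \in 1 + \J$ with
\[
w\psi(a)w^* = \psi'(a) \quad\text{and}\quad wu_g\gamma_g(w^*) = u'_g \qquad (a \in \A,\ g \in G).
\]
\end{thm}

\begin{proof}
If $w$ exists, take a carrier containing it. The cycle in Definition \ref{df:EssCodim} is then a compact perturbation of the degenerate cycle given by $w$.

Conversely, suppose that the class vanishes in the carrier $\E$. Take $Y$ and $T_n$ from Lemma \ref{lem:Stable}. The $T_n$ are unitaries in $1 + \mathbb{K}(\I \oplus Y) \subseteq \E_Y$. With $\E$ regarded as a subalgebra of $\E_Y$, the conclusion of that lemma reads
\[
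T_n\psi(a) - \psi'(a)T_n \to 0 \quad\text{and}\quad T_nu_g - u'_g\,g(T_n) \to 0
\]
in $\E_Y$. Take $\kappa : \E_Y \to \C_\infty$ from Theorem \ref{thm:Absorption}. It is equivariant and fixes $\E$. So the unitaries $\kappa(T_n) \in 1 + \J$ satisfy the required equations asymptotically. Apply the $\epsilon$-test.
\end{proof}

We next show that lifts extend uniquely along $KK^G$-equivalences.

\begin{thm}\label{thm:Lifting}
Let $\phi : \A \to \B$ be an equivariant *-homomorphism of admissible $G$-algebras which is invertible in $KK^G$. Let $\theta : \B \to \C^\infty$ and $\rho : \A \to \C_\infty$ be equivariant *-homomorphisms with $q \circ \rho = \theta \circ \phi$.

Then there is an equivariant *-homomorphism $\psi : \B \to \C_\infty$ with $q \circ \psi = \theta$ and $\psi \circ \phi = \rho$. Any two such maps are conjugate by an invariant unitary.
\end{thm}

\begin{proof}
For every separable $G$-algebra $\I$, restriction along $\phi$ gives bijections
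\[
\phi^* : KK^G_i(\B,\I) \to KK^G_i(\A,\I) \qquad (i = 0, 1).
\]
If $\psi$ and $\psi'$ are two solutions, then $\phi^*[(\psi,1) : (\psi',1)]$ is the class of a degenerate cycle. So uniqueness follows from Theorem \ref{thm:Uniqueness}. We prove existence in four steps.

\emph{Step 1: an odd cycle.} By the Choi--Effros theorem, $\theta$ lifts to a u.c.p.\ map $\Theta_0 : \B \to l^\infty(\C)$. The F\o lner averages $|L|^{-1}\sum_{h \in L}\gamma_h \circ \Theta_0 \circ \beta_h^{-1}$ are u.c.p.\ lifts which are approximately equivariant. Apply the $\epsilon$-test, with each $X_n$ the set of u.c.p.\ maps $\B \to \C$. This gives an equivariant u.c.p.\ lift $\Theta : \B \to \C_\infty$. Then $\E = C^*(\Theta(\B), \rho(\A))$ is a carrier for $\theta$. As before, let $\I = \E \cap \J$ and $\pi : \E \to \B$.

The Stinespring module $Z = \B \otimes_\Theta \I$ is a $(\B,\I)$-module. The map $W : \I \to Z$, $y \mapsto 1 \otimes y$, is an invariant adjointable isometry with $W^*bW = \Theta(b)$. Since $\Theta$ is multiplicative modulo $\I$, the projection $P = WW^*$ commutes with $\B$ modulo compacts. So $(Z, P)$ is an odd cycle.

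Over $\A$, the isometry $W : \I_{\rho,1} \to Z$ is an essential intertwiner. Rotation by $W$ joins $P \oplus 0$ to the degenerate cycle $0 \oplus 1$ on $Z \oplus \I_{\rho,1}$. So $\phi^*[Z,P] = 0$, and hence $[Z,P] = 0$.

\emph{Step 2: an even cycle.} By $(*)$, there is a degenerate cycle $(Y, Q)$ such that $P \oplus Q$ is joined through cycles to a degenerate $P_0$ on $Z \oplus Y$. The images of $P_0$ and $P \oplus Q$ in the equivariant Paschke dual algebra are homotopic projections, so they are equivalent.

Put $X^0 = P_0(Z \oplus Y)$ and $H = QY$. Both are $(\B,\I)$-modules. Identifying $PZ$ with $\I$, we obtain an operator $T : X^0 \to X =_{df} \I \oplus H$ with the following properties:
\begin{equation}\label{eq:T}
\text{$T$ is unitary, $g(T) = T$, and $\hat{x}T = T\pi(x)$ $(x \in \E)$, all modulo compacts.}
\end{equation}
Let $\A$ act on $X^0$ through $\phi$, and on $X$ by $a \mapsto \widehat{\rho(a)}$. Then $T$ is an even cycle, with a class $[T] \in KK^G(\A,\I)$.

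We may add any even cycle for $(\B,\I)$ to $T$, enlarging $X^0$ and $H$, and \eqref{eq:T} still holds. Since $\phi^*$ is surjective, we can therefore assume that $[T] = 0$.

\emph{Step 3: a lift.} By Lemma \ref{lem:Stable}, $T \oplus 1_{Y'}$ is a compact perturbation of a unitary, for some countably generated Hilbert $\I$-module $Y'$. This statement involves no actions, so by Kasparov's stabilization theorem we may take $Y' = l_2 \otimes \I$. A unital covariant representation of $(\B,G)$ on $l_2$ makes this a $(\B,\I)$-module. Adding it to $X^0$ and to $H$ changes neither \eqref{eq:T} nor $[T]$. So we may assume that $T$ is unitary.

By \eqref{eq:T}, $\Psi(b) = (b, TbT^*)$ defines a *-homomorphism $\B \to \E_H$, and $U_g = T\,g(T)^*$ defines a cocycle in $1 + \mathbb{K}(X)$. They satisfy $U_g\,g(\Psi(b))\,U_g^* = \Psi(\beta_g(b))$. Take $\kappa$ from Theorem \ref{thm:Absorption}, and put
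\[
\psi_0 = \kappa \circ \Psi \quad\text{and}\quad u_g = \kappa(U_g).
\]
Then $(\psi_0, u)$ is a lift of $\theta$ in the carrier $\kappa(\E_H)$, whose ideal is $\I' = \kappa(\mathbb{K}(X))$.

\emph{Step 4: comparison on $\A$.} Both $(\psi_0 \circ \phi, u)$ and $(\rho, 1)$ are lifts of $\theta \circ \phi$ in the carrier $\kappa(\E_H) \cap q^{-1}(\theta(\phi(\A)))$. The ideal of this carrier is again $\I'$.

The module $X$ is an equivariant Morita equivalence between $\I' \cong \mathbb{K}(X)$ and $\I$. It carries the essential codimension of these two lifts to the class of $(X', X, 1)$. Here $X'$ is $X$ with $a \in \A$ acting as $T\phi(a)T^*$ and $g \in G$ acting as $U_g\,g$. The operator $T$ is a unitary intertwiner from $X^0$ to $X'$. So this class is $[T] = 0$.

By Theorem \ref{thm:Uniqueness}, there is a unitary $w \in 1 + \J$ with $\Ad w \circ \psi_0 \circ \phi = \rho$ and $wu_g = \gamma_g(w)$ for all $g$. The second identity says that $\psi = \Ad w \circ \psi_0$ is equivariant. So $\psi$ is as required.
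\end{proof}

\section{Rigidity of actions}
\label{sec:Rigidity}

We combine the last theorem with the tracial results of Section \ref{sec:TraceKernel}.

\begin{thm}\label{thm:Extension}
Let $\phi : \A \to \B$ be an equivariant *-homomorphism of admissible $G$-algebras which is invertible in $KK^G$ and induces a bijection $T(\phi) : T(\B) \to T(\A)$. Let $\C$ be regular, and let $\rho : \A \to \C_\infty$ be an equivariant *-homomorphism.

Then there is an equivariant *-homomorphism $\psi : \B \to \C_\infty$ with $\psi \circ \phi = \rho$. Any two such maps are conjugate by an invariant unitary.
\end{thm}

\begin{proof}
The map $\tau \mapsto T(\phi)^{-1}(\tau \circ q \circ \rho)$ from $T(\C^\infty)$ to $T(\B)$ is continuous, affine and equivariant. By Theorem \ref{thm:CETW} and Lemma \ref{lem:Tracial}(b), it is induced by an equivariant *-homomorphism $\theta : \B \to \C^\infty$. By Lemma \ref{lem:Tracial}(a), after conjugating $\theta$ by an invariant unitary we have $\theta \circ \phi = q \circ \rho$. Theorem \ref{thm:Lifting} now provides $\psi$.

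Let $\psi'$ be a second solution. Since $T(\phi)$ is injective, $q \circ \psi$ and $q \circ \psi'$ induce the same map on traces. By Lemma \ref{lem:Tracial}(a) they are conjugate by an invariant unitary, which necessarily commutes with $q(\rho(\A))$. By Lemma \ref{lem:LiftUnitary}, it lifts to an invariant unitary commuting with $\rho(\A)$. After conjugating by this lift, we may assume that $q \circ \psi = q \circ \psi'$. Then the uniqueness part of Theorem \ref{thm:Lifting} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Both $\A$ and $\B$ are regular. Identify $\A$ with $\phi(\A) \subseteq \B$, so that $\A_\infty \subseteq \B_\infty$. Theorem \ref{thm:Extension} with $\C = \A$ gives an equivariant *-homomorphism $\psi : \B \to \A_\infty$ which is the identity on $\A$.

Regarded as a map into $\B_\infty$, this $\psi$ agrees on $\A$ with the inclusion $\B \subseteq \B_\infty$. By Theorem \ref{thm:Extension} with $\C = \B$, there is an invariant unitary $v \in \B_\infty$ with $v^*bv = \psi(b)$ for all $b \in \B$. Thus $v$ commutes with $\A$, and $v^*\B v \subseteq \A_\infty$.

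We finish with a one-sided Elliott intertwining. Let $\{a_j\}$ and $\{b_j\}$ be dense sequences in $\A$ and $\B$, and let $\{g_j\}$ enumerate $G$. Represent $v$ by a sequence of unitaries. From its terms, choose inductively unitaries $v_n \in \B$, together with elements $a_{n,j} \in \A$ for $j \leq n$. Writing $w_n = v_1\cdots v_n$, we can arrange that:
\begin{enumerate}
\item $w_n^*b_jw_n \approx_{2^{-n}} a_{n,j}$ for $j \leq n$;
\item $v_nav_n^* \approx_{2^{-n}} a$ whenever $a = a_j$ with $j \leq n$, or $a = a_{m,j}$ with $m < n$;
\item $\beta_{g_j}(v_n) \approx_{2^{-n}} v_n$ for $j \leq n$.
\end{enumerate}
By (2), $\Ad w_n$ converges pointwise on $\A$ to an injective *-homomorphism $\Phi$. By (1) and (2), $\|\Phi(a_{n,j}) - b_j\| \leq 2^{1-n}$, so $\Phi$ is surjective. By (3), the cocycles $w_n\beta_g(w_n^*)$ converge to a cocycle $c_g$. On $\A$ we have
\[
\Ad(w_n\beta_g(w_n^*)) \circ \beta_g \circ \Ad w_n = \Ad w_n \circ \alpha_g,
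\]
and the limit of this identity is $\Ad c_g \circ \beta_g \circ \Phi = \Phi \circ \alpha_g$.
\end{proof}

For amenable $G$, a morphism in $KK^G$ is invertible as soon as its restriction to every finite subgroup is invertible. This follows from the Higson--Kasparov theorem \cite{HK}; see \cite[Theorem 8.5]{MN}. So for torsion-free groups, the invertibility hypothesis no longer involves the actions.

\begin{cor}\label{cor:TorsionFree}
Let $G$ be torsion-free, let $\A$ and $\B$ be regular $G$-algebras, and let $\phi : \A \to \B$ be an equivariant *-homomorphism which is bijective on traces. If $\phi$ is a $KK$-equivalence, then the conclusion of Theorem \ref{thm:Main} holds. In particular, it holds if $\A$ and $\B$ satisfy the UCT and $\phi$ is an isomorphism on $K$-theory.
\end{cor}

\begin{cor}\label{cor:Absorb}
Let $G$ be torsion-free, let $\D$ be strongly self-absorbing, and let $\A$ be a regular $G$-algebra with $\A \cong \A \otimes \D$. Then $\alpha$ is cocycle conjugate to $\alpha \otimes \delta$ for every action $\delta$ of $G$ on $\D$.
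\end{cor}

\begin{proof}
The algebra $\D$ is simple and nuclear. It has a tracial state because $\A$ does, and this trace $\tau_\D$ is unique. So the traces of $\A \otimes \D$ are the $\tau \otimes \tau_\D$ with $\tau \in T(\A)$, and $\phi = \id_\A \otimes 1_\D$ is bijective on traces.

The action $\alpha \otimes \delta$ is equivariantly $\Z$-stable because $\alpha$ is. It is also strongly outer. Indeed, suppose that $g \neq 1$ and that $\alpha_g \otimes \delta_g$ is implemented by a unitary $v^*$ in $\pi_\tau(\A)'' \mathbin{\overline{\otimes}} \pi_{\tau_\D}(\D)''$. A nonzero slice $x \in \pi_\tau(\A)''$ of $v$ satisfies $yx = x\alpha_g(y)$ for all $y$, which contradicts Lemma \ref{lem:Outer} below.

By \cite{DW} and \cite{Winter}, $\id_\D \otimes 1_\D$ is asymptotically unitarily equivalent to an isomorphism $\D \to \D \otimes \D$. So it is a $KK$-equivalence. Since $\A \cong \A \otimes \D$, the same is true of $\phi$. Apply Corollary \ref{cor:TorsionFree}.
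\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SSA}]
If $\D$ has no trace, then it is a Kirchberg algebra and the result is in \cite{GSKP}. Otherwise $\D$ has a unique trace and is $\Z$-stable \cite{Winter}, so every action of $G$ on $\D$ is equivariantly $\Z$-stable \cite{SzaboSI}. Let $\alpha$ and $\beta$ be strongly outer actions on $\D$. By Corollary \ref{cor:Absorb}, $\alpha$ is cocycle conjugate to $\alpha \otimes \beta$, and $\beta$ is cocycle conjugate to $\beta \otimes \alpha$. These two tensor products are conjugate.
\end{proof}

\section{Technical lemma}
\label{sec:Technical}

As before, $\C$ is a regular $G$-algebra. From the earlier sections we use only the $\epsilon$-test, the notion of independence, and Lemma \ref{lem:Lebesgue}. We begin with a standard fact.

\begin{lem}\label{lem:Outer}
Let $\tau \in T(\C)$ and $g \neq 1$, and suppose that $\gamma_g$ extends to an automorphism of $\N = \pi_\tau(\C)''$. If $x \in \N$ satisfies $yx = x\gamma_g(y)$ for all $y \in \N$, then $x = 0$.
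\end{lem}

\begin{proof}
Both $xx^*$ and $x^*x$ are central. So the partial isometry $v$ in the polar decomposition of $x$ is a unitary of $\N z$ for a central projection $z$, and $\gamma_g(y)z = v^*yv$ for all $y$. Taking $y = z$ and $y = \gamma_g^{-1}(z)$ gives $\gamma_g(z) = z$. If $z \neq 0$, then $\tau(z\,\cdot\,)/\tau(z)$ is a $\gamma_g$-invariant trace. Its GNS closure is $\N z$, on which $\gamma_g$ is inner. This contradicts strong outerness.
\end{proof}

\begin{lem}\label{lem:Uncorrelated}
For every separable $\Sep \subseteq \C^\infty$ there is a unitary $u \in \C^\infty \cap \Sep'$ with $\tau(u^*\gamma_g(u)s) = 0$ for all $g \neq 1$, $s \in \Sep$ and $\tau \in T_\infty$.
\end{lem}

\begin{proof}
Fix finite sets $F \subseteq \C$ and $K \subseteq G \setminus \{1\}$. For a contraction $y \in \C$, let $\omega(y)$ be the tuple of continuous affine functions on $T(\C)$ given by
\[
\tau \mapsto \tau(y^*\gamma_g(y)s), \qquad \tau \mapsto \tau(|ys - sy|^2), \qquad \tau \mapsto \tau(1 - y^*y) \qquad (g \in K,\ s \in F).
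\]
It suffices to find $y$ with $\omega(y)$ uniformly small. Indeed, we may then choose the $n$th coordinate of $u$ by applying this to the $n$th coordinates of the first $n$ terms of a dense sequence in $\Sep$, with tolerance $1/n$ and with $K$ increasing to $G \setminus \{1\}$.

\emph{Step 1.} Given $\tau_1, \dots, \tau_m \in T(\C)$, we show that some convex combination of the $\omega(y)$ is as small as we like at these traces.

Let $\tau$ be a countable convex combination, with nonzero weights, of all the traces $\tau_i \circ \gamma_g$. Put $\N = \pi_\tau(\C)''$. The action extends to $\N$, and each $\tau_i$ is dominated by a multiple of $\tau$. The algebra $\N$ is injective and of type II$_1$ with separable predual. So $\N \cong Z(\N) \mathbin{\overline{\otimes}} \R$ by Connes' theorem \cite{Connes}. Hence there is a unital matrix subalgebra $\M_k \subseteq \N$, with matrix units $e_{ij}$, such that all unitaries of $\N_1 = \M_k' \cap \N$ almost commute with $F$ in the $2$-norm of $\tau$.

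Consider the closed convex hull in $L^2(\N,\tau)^K$ of the tuples $(y^*\gamma_g(y))_{g \in K}$, where $y$ ranges over the unitaries of $\N_1$. Let $(x_g)$ be its element of least norm; each $x_g$ lies in $\N$. The hull is preserved by the isometries $(z_g) \mapsto (y^*z_g\gamma_g(y))$. So $yx_g = x_g\gamma_g(y)$ for all $y \in \N_1$.

For fixed $j$ and $l$, the element $x = \sum_i e_{ij}x_g\gamma_g(e_{li})$ satisfies $yx = x\gamma_g(y)$ for $y \in \N_1$ and for $y \in \M_k$. Hence it does so for all $y \in \N$, and $x = 0$ by Lemma \ref{lem:Outer}. It follows that $e_{jj}x_g\gamma_g(e_{ll}) = 0$ for all $j$ and $l$, so $x_g = 0$.

Thus some convex combination of the tuples $(y^*\gamma_g(y))_{g \in K}$ has small $2$-norm. By the Kaplansky density theorem, we may replace the finitely many unitaries involved by contractions in $\C$. This completes Step 1.

\emph{Step 2.} Every bounded functional on the continuous affine functions on $T(\C)$ is a linear combination of finitely many point evaluations. So by Step 1 and the Hahn--Banach theorem, some convex combination $\sum_i\lambda_i\omega(y_i)$ is uniformly small on $T(\C)$.

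By Lemma \ref{lem:Lebesgue}, there are invariant projections $p_i \in \C^\infty \cap \C'$ with sum $1$ such that $\tau(p_ic) = \lambda_i\tau(c)$ for all $c \in \C$ and $\tau \in T_\infty$. Put $y = \sum_i p_iy_i$. For every limit trace $\tau$, the expressions defining $\omega(y)$ take the values $\sum_i\lambda_i\omega(y_i)(\tau|_\C)$. Represent $y$ by a sequence of contractions in $\C$. Any late enough term of this sequence has $\omega$ uniformly small.
\end{proof}

The translates of $u$ are uncorrelated, but they need not commute. A central limit argument makes them commuting and independent. Let $\nu$ be the wrapped normal distribution on $\mathbb{T}$. Its Fourier coefficients are $e^{-n^2/2}$, and it has no atoms. Let $G$ act on $L^\infty(\mathbb{T}^G, \nu^G)$ by the shift.

\begin{lem}\label{lem:Technical}
For every separable unital invariant C*-subalgebra $\Sep \subseteq \C^\infty$, there is an equivariant *-homomorphism $L^\infty(\mathbb{T}^G, \nu^G) \to \C^\infty$ which is independent of $\Sep$.
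\end{lem}

\begin{proof}
Take $u$ from Lemma \ref{lem:Uncorrelated}. Since $u$ commutes with $\Sep$, taking adjoints shows that also $\tau(u\gamma_g(u^*)s) = 0$ for $g \neq 1$. By Lemma \ref{lem:Lebesgue}, there is an invariant Haar unitary $z$ which is independent of the algebra generated by $\Sep$ and the translates of $u$. Then $y = (zu + z^*u^*)/\sqrt{2}$ is self-adjoint, commutes with $\Sep$, has norm at most $\sqrt{2}$, and satisfies
\begin{equation}\label{eq:Cov}
\tau(\gamma_g(y)s) = 0 \quad\text{and}\quad \tau(\gamma_g(y)\gamma_h(y)s) = \delta_{g,h}\,\tau(s)
\end{equation}
for all $g, h \in G$, $s \in \Sep$ and $\tau \in T_\infty$.

We iterate this. Put $\Sep_1 = \Sep$. Choose $y_j$ in this way for $\Sep_j$, and let $\Sep_{j+1}$ be generated by $\Sep_j$ and the translates of $y_j$. Define
\[
v_N =_{df} \prod_{j=1}^N\exp(iy_j/\sqrt{N}) \in \C^\infty \cap \Sep'.
\]
Fix $g_1, \dots, g_k \in G$, not necessarily distinct, and integers $n_1, \dots, n_k$. For a unitary $v$, put
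\[
W(v) = \gamma_{g_1}(v)^{n_1}\cdots\gamma_{g_k}(v)^{n_k}, \qquad\text{and let}\quad Q = \sum_{g \in G}\Big(\sum_{l : g_l = g}n_l\Big)^2.
\]
Translates of different $y_j$ commute. So $W(v_N) = W_N\cdots W_1$, where $W_j = W(\exp(iy_j/\sqrt{N})) \in \Sep_{j+1}$. Expand $W_j$ to second order and use \eqref{eq:Cov}. This gives
\[
\Big|\tau(W_js) - \Big(1 - \frac{Q}{2N}\Big)\tau(s)\Big| \leq C N^{-3/2}\|s\| \qquad (s \in \Sep_j,\ \tau \in T_\infty),
\]
where $C$ depends only on $n_1, \dots, n_k$. Applying this for $j = N, \dots, 1$ shows that $\tau(W(v_N)s) \to e^{-Q/2}\tau(s)$ for $s \in \Sep$, uniformly in $\tau \in T_\infty$. By the $\epsilon$-test, there is a unitary $v \in \C^\infty \cap \Sep'$ such that
\begin{equation}\label{eq:Gauss}
\tau(W(v)s) = e^{-Q/2}\tau(s)
\end{equation}
for all words $W$, all $s \in \Sep$ and all $\tau \in T_\infty$.

For a commutator word we have $Q = 0$. Then $\tau(W(v)) = 1$ for all $\tau \in T_\infty$, so $W(v) = 1$. Thus the unitaries $\gamma_g(v)$ commute, and they define an equivariant *-homomorphism $C(\mathbb{T}^G) \to \C^\infty \cap \Sep'$. The numbers $e^{-Q/2}$ are the Fourier coefficients of $\nu^G$. So by \eqref{eq:Gauss} this map is independent of $\Sep$, and it extends to $L^\infty(\mathbb{T}^G, \nu^G)$.
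\end{proof}

\end{document}
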